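\documentclass[reqno]{amsart}
\usepackage[margin=1.0in]{geometry}
\usepackage{amssymb,enumerate,mathrsfs}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\sL}{\mathscr L}
\renewcommand{\div}{\operatorname{div}}

\begin{document}

\title[Point charges in a distributional environment]{Point charges in a distributional environment:\\ global solutions and propagation of chaos}
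\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $N$ point charges in $\R^3$ subject to Coulomb repulsion, to independent white noise forces, and to a common force field which is only a distribution, in the paracontrolled class of Hao, Zhang, Zhu and Zhu. We prove that the limiting Vlasov--Poisson--Fokker--Planck dynamics in this environment is globally well posed for data of any size, and that the particle system is well posed. We then prove propagation of chaos on every finite time interval, without cutoff and with an algebraic rate in probability. This settles the propagation of chaos problem raised by those authors for static environments that are divergence free in the velocity, with the Coulomb force in place of a bounded kernel.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the kinetic equation on $\R^3\times\R^3$
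\begin{equation}\label{PDE}
\partial_tf=\Delta_vf-v\cdot\nabla_xf-\div_v\big((W+K*\rho)f\big),\qquad \rho=\int f\dd v,\qquad K(x)=\frac{x}{|x|^3},
\end{equation}
and its derivation from the particle system
\begin{equation}\label{PS}
\mathrm dX_i=V_i\dd t,\qquad \mathrm dV_i=W(X_i,V_i)\dd t+\frac1N\sum_{j\ne i}K(X_i-X_j)\dd t+\sqrt2\dd B_i,\qquad 1\le i\le N.
\end{equation}
Here the $B_i$ are independent Brownian motions, and the initial states $Z_i(0)=(X_i(0),V_i(0))$ are independent with density $f_0$. The environment $W$ is a vector-valued distribution, such as a sample of a rough Gaussian field. A typical particle is expected to follow the distribution dependent SDE
\begin{equation}\label{DD}
\mathrm dX=V\dd t,\qquad \mathrm dV=W(X,V)\dd t+K*\rho_t(X)\dd t+\sqrt2\dd B,\qquad \rho_t=\mathrm{Law}(X_t),
\end{equation}
whose time marginals form the solution of \eqref{PDE}.

Hao, Zhang, Zhu and Zhu \cite{HZZZ} gave a meaning to such equations when $W$ has anisotropic H\"older regularity $-\alpha$ with $\alpha\in(\frac12,\frac23)$. They obtained existence for kernels with a singularity $|x|^{-r}$, $r<(1-\alpha)/3$, and uniqueness for bounded kernels. In \cite[Section 1.3]{HZZZ} they name the Coulomb interaction as a motivation, and they leave propagation of chaos in a distributional environment as a problem for future work. We treat the two questions together.

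The two singularities work against each other. With $W$ present, energy is not conserved, and the work of $W$ is finite only because the noise averages $W$ along trajectories. A strong force can undo this averaging, so every bound on the work of $W$ involves the impulse of the Coulomb force. That impulse, in turn, is controlled only through the energy. We have to close this loop twice: for the limit equation, and for the particles which have had close encounters.

\subsection{Main results}
Fix $T>0$ and $\alpha\in(\frac12,\frac23)$. We assume the following throughout.
\begin{enumerate}
\item[\bf(H)] $f_0$ is a bounded probability density with finite moments of all orders. The field $W$ does not depend on time. There are $W_n\in C_b^\infty(\R^6;\R^3)$ with $\div_vW_n=0$ which, for every $\kappa>0$, form an approximation sequence of $W$ as a renormalized vector field in $\mathbb B^\alpha_T(\varrho^\kappa)$, in the sense of \cite[Definition 3.15]{HZZZ}.
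\end{enumerate}
Here $\varrho\asymp(1+|x|^{1/3}+|v|)^{-1}$. The condition means that $W_n\to W$ in the weighted anisotropic space $\mathbf C_a^{-\alpha}(\varrho^\kappa)$, and that the resonant products $W_n\circ\nabla_v\mathscr I_\lambda W_n$ converge as well, where $\mathscr I_\lambda$ is the resolvent of the Kolmogorov operator. All that we use about it is collected in Proposition \ref{lin}. By \cite[Theorem 7.2 and Example 7.7]{HZZZ}, it holds for almost every sample of a centered Gaussian force $W(x)$ whose components are independent with covariance $|x-y|^{-a}$, $0<a<\frac49$, for a suitable $\alpha$.

Fix a smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,\frac12]$ and $\chi=1$ on $[1,\infty)$, and put $K_n(x)=\chi(n|x|)K(x)$. Let $P^N_n$ and $Q_n$ be the laws of the solutions of \eqref{PS} and \eqref{DD} with $(W,K)$ replaced by $(W_n,K_n)$. These equations have Lipschitz coefficients.

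For a bounded field $E(t,x)$, let $Q^E$ be the martingale solution of \eqref{DD} with $K*\rho_t$ replaced by $E$ and with initial density $f_0$; see Proposition \ref{lin}. A law $Q$ on $C([0,T];\R^6)$ is called a \emph{solution of \eqref{DD}} if its spatial marginals satisfy $\sup_{t\le T}\||K|*\rho_t\|_\infty<\infty$ and $Q=Q^{K*\rho}$.

\begin{theorem}\label{T1}
Under {\bf(H)}, equation \eqref{DD} has a unique solution $Q$, and $Q_n\to Q$ weakly. The time marginals $f_t$ of $Q$ satisfy $f_t\le\|f_0\|_\infty$ and have bounded moments of all orders on $[0,T]$.
\end{theorem}

We measure the distance between measures on $\R^6$ by
\[
\|\nu\|_*=\sup_{\|\psi\|_\cC\le1}|\jb{\nu,\psi}|,\qquad
\|\psi\|_\cC=\|\psi\|_\infty+\|\nabla_v\psi\|_\infty+\|\nabla_v^2\psi\|_\infty+\sup_{x\ne y,\,v}\frac{|\psi(x,v)-\psi(y,v)|}{|x-y|^{2/3}}.
\]
This norm metrizes weak convergence of probability measures. Write $\mu_t=\frac1N\sum_i\delta_{Z_i(t)}$.

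\begin{theorem}\label{T2}
Assume {\bf(H)}.
\begin{enumerate}[(i)]
\item For each $N$, the laws $P^N_n$ converge weakly as $n\to\infty$ to a law $P^N$, under which no two particles ever meet. We call $P^N$ the solution of \eqref{PS}.
\item There is a constant $C=C(T,\alpha,W,f_0)$ such that for all $N\ge2$,
\[
P^N\Big(\sup_{t\le T}\|\mu_t-f_t\|_*>N^{-1/200}\Big)\le C(\log N)^{-4}.
\]
\item For each $k$, the law of the trajectories $(Z_1,\dots,Z_k)$ under $P^N$ converges weakly to $Q^{\otimes k}$ as $N\to\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
No smallness is required of $T$, $f_0$ or $W$. For a random environment, the results hold for almost every sample. The exponents in (ii) are not optimal. Repulsion and the condition $\div_vW=0$ are both essential to the proofs. The second condition is also assumed for the nonlinear equation in \cite[Theorem 1.2]{HZZZ}, and it is automatic when $W$ depends only on $x$.
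\end{remark}

\subsection{Sketch of proofs and structure of the paper}
Section \ref{S2} extracts from \cite{HZZZ} a corrector of Zvonkin type \cite{Zv} with a free parameter $\lambda$. It replaces $W$ by a force of size $\lambda^{\alpha/2}$, at the price of a relative error $\lambda^{-(1-\alpha)/2}$ in every other force.

In Section \ref{S3} we prove Theorem \ref{T1}. A scale invariant form of the Pfaffelmoser--Schaeffer argument bounds the Coulomb impulse by $H^{5/7}$, where $H$ is the kinetic energy. The corrector then gives $H\lesssim H^{1/2+5\alpha/7}$, up to small losses. This closes because $\alpha<\frac7{10}$.

Section \ref{S4} concerns an arbitrary group of $m$ charges. We combine the corrected energy with two virial inequalities and obtain bounds that are polynomial in $m$ and uniform in $n$. They imply Theorem \ref{T2}(i).

In Section \ref{S5} we complete the proof of Theorem \ref{T2}. A particle is called good as long as the force that it exerts on the others can be removed by a Girsanov transform with density bounded below. After this transform it is a test particle, and Liouville's theorem bounds its density whatever the other particles do. About $N^{2/3}$ particles cease to be good. The danger is that $W$ accelerates them until they spoil the remaining ones in a chain reaction. Section \ref{S4} excludes this when $\alpha<\frac23$, which is the whole range of \cite{HZZZ}.

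\subsection{Further relevant literature}
Without an environment, global solutions of the three-dimensional Vlasov--Poisson system were constructed in \cite{Pf,Sc,LP}, and those of its Fokker--Planck version in \cite{Bo}. In Section \ref{S3} the splitting of phase space is Schaeffer's \cite{Sc}, and the choice of time windows by impulse follows Pallard \cite{Pa}.

Propagation of chaos for second order systems was proved for bounded forces in \cite{JW} and for square integrable forces in \cite{BDJ}. The planar Coulomb case is treated in \cite{BJS,DJ}. In dimension three with noise, Feng and Wang \cite{FW}, building on \cite{BJS}, reach the Coulomb force on a short time interval. Nam and Nguyen \cite{NN} cover sub-Coulomb forces on long intervals. See also \cite{JWu} for Riesz forces. These works do not consider a distributional environment. The closest results with singular external fields are those of Hao, Zhang and Zhao \cite{HZZ}, for kinetic systems with Kato class interactions, and of Bondi, Issoglio and Russo \cite{BIR}, for first order systems in irregular media.

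Removing the influence of a few particles by a partial Girsanov transform is an idea of Jabir, Talay and Toma\v sevi\'c \cite{JTT}. A division into good and bad particles is used for cutoff Coulomb forces in \cite{FP}. The virial functionals of Section \ref{S4} are particle analogues of Morawetz and interaction Morawetz functionals; see \cite{CKSTT}.

\subsection{Notations and conventions}
We write $z=(x,v)$ and $\jb z=(1+|z|^2)^{1/2}$. The convolution of a function of $x$ with a measure on $\R^6$ is taken with the spatial marginal. We fix a smooth radial probability density $\eta$ supported in the unit ball of $\R^3$, and set $\eta_r=r^{-3}\eta(\cdot/r)$. Constants in $\lesssim$ may depend on $T,\alpha,W,f_0$ and on auxiliary exponents, but never on $n$ or $N$. The numbering of statements in \cite{HZZZ} refers to the arXiv version of August 2021.

\section{Preliminaries}\label{S2}

\subsection{The linear theory}
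Let $\sL_n=\Delta_v+v\cdot\nabla_x+W_n\cdot\nabla_v$.

\begin{proposition}\label{lin}
\begin{enumerate}[(i)]
\item For every $n$ and $\lambda\ge1$ there is a smooth function $u=u_{n,\lambda}:[0,T]\times\R^6\to\R^3$ with $\partial_tu+\sL_nu+W_n=\lambda u$, such that for every $\sigma>0$,
\begin{equation}\label{cor}
|u|\le C_\sigma\lambda^{-1+\alpha/2}\jb z^\sigma,\qquad|\nabla_vu|\le C_\sigma\lambda^{-(1-\alpha)/2}\jb z^\sigma.
\end{equation}
For fixed $\lambda$, the functions $u_{n,\lambda}$ converge locally uniformly as $n\to\infty$.
\item Let $E\in L^\infty([0,T];C_b^\infty(\R^3))$, $t\le T$ and $\psi\in C_b^\infty(\R^6)$. The solution of
\begin{equation}\label{back}
\partial_s\varphi+\sL_n\varphi+E\cdot\nabla_v\varphi=0\quad\text{on }[0,t],\qquad\varphi(t)=\psi,
\end{equation}
satisfies $|\varphi|\le\|\psi\|_\infty$ and $|\nabla_v\varphi|\le C\|\psi\|_\cC\jb z$, where $C$ depends on $E$ only through $\|E\|_\infty$.
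\item For bounded measurable $E(t,x)$, the linear SDE with drift $W+E$ and initial density $f_0$ has a unique martingale solution $Q^E$ in the sense of \cite[Definition 6.1]{HZZZ}. Let $E_n$ be the mollifications of $E$, or smooth fields converging uniformly to $E$. Then the laws with drift $W_n+E_n$ converge weakly to $Q^E$, and the corresponding solutions of \eqref{back} converge locally uniformly.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider the equation $\partial_tw=(\Delta_v+v\cdot\nabla_x+b\cdot\nabla_v)w+g$. Theorem 4.7 of \cite{HZZZ} bounds $w$ in the kinetic H\"older space $\mathbb S^{2-\alpha}_{T,a}(\varrho^{c\kappa})$, $c=c(\alpha)$, in terms of the renormalized pair $(b,g)$ and of $\|w(0)\|_{\mathbf C_a^\gamma}$, $\gamma>1+\alpha$. It also gives convergence along approximation sequences. By \cite[Lemma 3.10]{HZZZ}, $\nabla_vw$ is then bounded in $\mathbb S^{1-\alpha}_{T,a}(\varrho^{c\kappa})$. A bounded field may be added to $W$, by \cite[Lemma 3.16]{HZZZ}. Since $\|\psi\|_{\mathbf C_a^\gamma}\lesssim\|\psi\|_\cC$ for $\gamma<2$, reversing time gives (ii) and the last claim of (iii). The rest of (iii) is \cite[Theorem 6.3]{HZZZ} with $K=0$, whose proof identifies the solution as the limit of the smooth approximations.

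For (i), take $b=g=W_n$ and $w(0)=0$. The time regularity contained in the above norms gives
\[
|w(r)|\lesssim r^{1-\alpha/2}\jb z^\sigma,\qquad|\nabla_vw(r)|\lesssim r^{(1-\alpha)/2}\jb z^\sigma.
\]
The function
\[
u(t)=\int_0^{T-t}e^{-\lambda r}\partial_rw(r)\dd r=\int_0^{T-t}\lambda e^{-\lambda r}w(r)\dd r+e^{-\lambda(T-t)}w(T-t)
\]
has the required properties.
\end{proof}

\subsection{One particle under an arbitrary force}
Let $b$ be a bounded progressively measurable process, let $Z_0$ have density $f_0$, and suppose that
\begin{equation}\label{one}
\mathrm dX=V\dd t,\qquad \mathrm dV=(W_n(Z)+b)\dd t+\sqrt2\dd B.
\end{equation}
By It\^o's formula, the corrected velocity $Y=V+u(t,Z)$ satisfies
\begin{equation}\label{Y}
\mathrm dY=(\lambda u+b+b\cdot\nabla_vu)\dd t+\sqrt2(I+\nabla_vu)\dd B.
\end{equation}
Equivalently, with $M=\sqrt2\int_0^\cdot\nabla_vu\dd B$,
\begin{equation}\label{Vid}
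V_t-V_s-\int_s^tb=u(s,Z_s)-u(t,Z_t)+\int_s^t(\lambda u+b\cdot\nabla_vu)+\sqrt2(B_t-B_s)+M_t-M_s.
\end{equation}

\begin{lemma}\label{mom}
Let $L\ge1$, and let $\vartheta\le T$ be a stopping time with $\int_0^\vartheta|b|\le L$. Put $Z^*=\sup_{t\le\vartheta}\jb{Z_t}$. Then for $p\ge2$ and $h\in(0,1]$,
\[
\|Z^*\|_{L^p}\le C_pL^2,\qquad \bE\sup_{s,t\le\vartheta,\ |t-s|\le h}\Big|V_t-V_s-\int_s^tb\Big|\lesssim L^2h^{1/6}.
\]
\end{lemma}

\begin{proof}
Use \eqref{Vid} with $\lambda=1$ and $\sigma=\frac12$. The Burkholder--Davis--Gundy inequality gives $\|Z^*\|_{L^p}\lesssim1+L\|Z^*\|_{L^p}^{1/2}$. The left side is finite because $W_n$ is bounded, so the first estimate follows. Now take $\lambda=1/h$. The Brownian term contributes $O(h^{1/3})$ and all other terms contribute $O(L^2h^{(1-\alpha)/2})$. Finally, $(1-\alpha)/2>\frac16$.
\end{proof}

If $b=E(t,X_t)$ with $E$ deterministic and Lipschitz in $x$, the stochastic flow of \eqref{one} preserves Lebesgue measure, since $\div_vW_n=0$. Hence we have \emph{Liouville's bound}: the density of $Z_t$ is at most $\|f_0\|_\infty$.

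\begin{lemma}\label{int}
Let $0\le g\le\|f_0\|_\infty$ on $\R^6$, $a\ge0$ and $1\le q<\infty$. Then
\begin{equation}\label{i1}
\Big\|\int\jb z^ag\dd v\Big\|_q^q\lesssim\int\jb z^{aq+4(q-1)}g\dd z,\qquad\Big\|\int g\dd v\Big\|_{5/3}^{5/3}\lesssim\int|v|^2g\dd z.
\end{equation}
For functions $\rho$ on $\R^3$ and finite signed measures $\nu$ on $\R^6$,
\begin{gather}
\||K|*\rho\|_\infty\lesssim\min\big(\|\rho\|_1+\|\rho\|_4,\ \|\rho\|_{5/3}^{5/9}\|\rho\|_\infty^{4/9}\big),\label{i2}\\
\sup_{0<r\le1}\|\jb x^{-1}K*\eta_r*\nu\|_{9/8}\lesssim\|\nu\|_*.\label{i3}
\end{gather}
\end{lemma}

\begin{proof}
The first bound in \eqref{i1} is H\"older's inequality with the integrable weight $\jb v^{-4}$. The second bound in \eqref{i1} and both bounds in \eqref{i2} follow by splitting the integral at a suitable radius.

For \eqref{i3}, let $h=\jb x^{-1}h'$ with $\|h'\|_9\le1$. Then $\|h\|_9+\|h\|_{5/2}\lesssim1$, so $\|K*h\|_\infty\lesssim1$. By scaling, $\|K(\cdot+y)-K\|_{9/8}=C|y|^{2/3}$. Thus $\|\eta_r*K*h\|_\cC\lesssim1$, and \eqref{i3} follows by duality.
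\end{proof}

\section{Global well-posedness of the limit equation}\label{S3}

Let $f^n_t$ and $\rho^n_t$ be the phase space and spatial marginals of $Q_n$, and let $E_n=K_n*\rho^n$. The key to Theorem \ref{T1} is the following a priori estimate.

\begin{proposition}\label{apr}
We have $A_0:=\sup_n\sup_{t\le T}\||K|*\rho^n_t\|_\infty<\infty$.
\end{proposition}

\begin{proof}
Fix $n$, and let $Z$ solve the regularized equation \eqref{DD}. Put
\[
F_t=|K|*\rho^n_t\ge|E_n(t)|,\qquad\Gamma=2+\sup_{t\le T}\|F_t\|_\infty,\qquad H=1+\sup_{t\le T}\bE|V_t|^2.
\]
These are finite by Lemmas \ref{mom} and \ref{int}, since $K_n$ is bounded. Let $\delta>0$ be small. In this proof $a\preceq b$ means $a\le C_\delta\Gamma^{c\delta}b$ with an absolute constant $c$. It suffices to prove $\Gamma\preceq1$, and we may assume that $\Gamma$ is large.

({\sc Step 1}) We first discard atypical trajectories. Lemma \ref{mom} with $\vartheta=T$ gives $\|Z^*\|_{L^p}\lesssim\Gamma^2$. Take $\lambda=1$ and $\sigma=\delta/4$ in \eqref{Vid}, so that $\|\sup|M|\|_{L^p}\lesssim\Gamma^{\delta/2}$. Let
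\[
\Omega_0=\big\{Z^*\le\Gamma^3,\ |V_0|+\sup|B|+\sup|M|\le\Gamma^\delta\big\}.
\]
Then $\bP(\Omega_0^c)\lesssim\Gamma^{-p}$ for every $p$. On $\Omega_0$,
\begin{equation}\label{osc}
|V_t-V_s|\le C\Gamma^\delta\Big(1+\int_s^tF_r(X_r)\dd r\Big),\qquad 0\le s\le t\le T.
\end{equation}
By Liouville's bound, \eqref{i1} and \eqref{i2}, the trajectories in $\Omega_0^c$ contribute $O(1)$ to $F$. For the same reason, $\Omega_0^c$ contributes $O(1)$ to the expectation of any fixed polynomial in $\Gamma$ and $Z^*$.

({\sc Step 2}) We bound the impulse in terms of $H$. For $\Delta\in[0,T]$ let $\Lambda(\Delta)$ be the supremum of $\int_JF_s(X_s)\dd s$ over all trajectories in $\Omega_0$ and all intervals $J\subset[0,T]$ of length $\Delta$. The function $\Lambda$ is continuous and nondecreasing, and $\Lambda(0)=0$. Put $P_0=H^{2/7}$. Let $\Delta=T$ if $\Lambda(T)\le P_0$, and otherwise choose $\Delta$ with $\Lambda(\Delta)=P_0$. We claim that
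\begin{equation}\label{win}
P_0/\Delta\preceq H^{5/7}.
\end{equation}
Only the second case needs proof. By \eqref{osc}, on an interval $J$ of length $\Delta$ the velocity of each trajectory in $\Omega_0$ oscillates by at most some $P$, with $1\le P\preceq P_0$. Fix such an interval, and fix one trajectory $(\bar X,\bar V)$ from $\Omega_0$. We have
\[
\int_JF_s(\bar X_s)\dd s=\bE\int_J|X_s-\bar X_s|^{-2}\dd s.
\]
The event $\Omega_0^c$ contributes $O(\Delta)$. For $R>0$ put $\epsilon_s=R|V_s|^{-2}|V_s-\bar V_s|^{-1}$, and divide $\Omega_0\times J$ into three parts.
\begin{itemize}
\item Suppose $|V_s|\le10P$ or $|V_s-\bar V_s|\le10P$. The corresponding spatial density is at most $CP^3$, and its $L^{5/3}$ norm is at most $CH^{3/5}$. By \eqref{i2} the contribution is $O(\Delta H^{1/3}P^{4/3})$.
\item Suppose that both speeds exceed $10P$ and $|X_s-\bar X_s|\le\epsilon_s$. By Liouville's bound the contribution is at most
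\[
C\int_J\int_{1\le|v|\le\Gamma^3,\ |v-\bar V_s|\ge1}\frac{R\dd v\dd s}{|v|^2|v-\bar V_s|}\lesssim\Delta R\log\Gamma.
\]
\item Suppose that a trajectory is in neither case at some time $s_0\in J$, and put $w=V_{s_0}-\bar V_{s_0}$. Throughout $J$ we have $|V_s|\asymp|V_{s_0}|$ and $\epsilon_s\asymp\epsilon_{s_0}$. Moreover, the component of $X_s-\bar X_s$ along $w$ increases at speed at least $|w|/2$. Hence
\[
\int_J|X_s-\bar X_s|^{-2}\one_{|X_s-\bar X_s|>\epsilon_s}\dd s\lesssim\frac1{|w|\epsilon_{s_0}}=\frac{|V_{s_0}|^2}R\lesssim\frac{|V_{\min J}|^2}R.
\]
The contribution is $O(H/R)$.
\end{itemize}
Taking the supremum over $J$ and $\bar X$, we get
\[
P_0\le C\Delta\big(H^{1/3}P^{4/3}+R\log\Gamma\big)+CH/R.
\]
Choose $R=2CH/P_0$. Since $H^{1/3}P_0^{4/3}=H/P_0=H^{5/7}$, this proves \eqref{win}.

Now cover $[0,T]$ by at most $T/\Delta+1$ intervals of length $\Delta$. On each of them, $|V_s|\le|V_{\min J}|+P$ on $\Omega_0$, and $P\preceq H^{1/2}$. Therefore
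\begin{equation}\label{imp}
\Lambda(T)\preceq H^{5/7},\qquad\bE\int_0^T(1+|V_s|)F_s(X_s)\dd s\preceq H^{1/2+5/7}.
\end{equation}

({\sc Step 3}) We bound $H$ in terms of the impulse. Write $K_n=-\nabla\phi_n$ with $0\le\phi_n\le|x|^{-1}$. For any $\lambda\ge1$, \eqref{Y} gives
\[
\frac{\mathrm d}{\mathrm dt}\Big(\frac12\bE|Y|^2+\frac12\int\rho^n\,\phi_n*\rho^n\Big)
=\bE\big[\lambda u\cdot Y+(E_n\cdot\nabla_vu)\cdot Y+u\cdot E_n+|I+\nabla_vu|^2\big].
\]
The initial energy is bounded by Lemma \ref{int}, and the potential energy is nonnegative. Take $\lambda=H^{10/7}$, which is at most $C\Gamma^6$. By \eqref{cor}, Step 1 and \eqref{imp},
\[
H\preceq1+\lambda^{\alpha/2}H^{1/2}+\lambda^{-(1-\alpha)/2}H^{1/2+5/7}\lesssim H^{1/2+5\alpha/7}\le H^{41/42}.
\]
Thus $H\preceq1$. By \eqref{imp} and \eqref{osc}, $\sup_t|V_t|\preceq1$ on $\Omega_0$. By Liouville's bound, the trajectories in $\Omega_0$ then have spatial density $\preceq1$. Their mass is at most one, so \eqref{i2} and Step 1 yield $\Gamma\preceq1$.
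\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
{\bf(Existence)} By Proposition \ref{apr} and Lemma \ref{mom}, the laws $Q_n$ are tight and have uniformly bounded moments. By \eqref{i1}, the densities $\rho_t^n$ are bounded in every $L^q$, $q<\infty$. Let $Q_n\to Q$ along a subsequence. Then $\sup_t\|f^n_t-f_t\|_*\to0$, and the bounds pass to the limit. Split $K$ into a bounded Lipschitz kernel and a kernel that is small in $L^{4/3}$. This shows that $E_n\to K*\rho$ uniformly. Hence $Q=Q^{K*\rho}$ by Proposition \ref{lin}(iii).

{\bf(Uniqueness)} Let $Q,Q'$ be solutions with marginals $f,f'$ and fields $E,E'$. Let $g^n,g'^n$ be the marginals of the processes with drifts $W_n+\eta_{1/n}*E$ and $W_n+\eta_{1/n}*E'$. Apply It\^o's formula to the solution of \eqref{back} for the first drift, along the second process. Using Proposition \ref{lin}(ii), and then Lemmas \ref{mom} and \ref{int}, we obtain
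\[
\|g^n_t-g'^n_t\|_*\lesssim\int_0^t\big\langle g'^n_s,\jb z\,|\eta_{1/n}*(E_s-E'_s)|\big\rangle\dd s\lesssim\int_0^t\|f_s-f'_s\|_*\dd s.
\]
Let $n\to\infty$. Gronwall's inequality gives $f=f'$. Hence $E=E'$ and $Q=Q'$. In particular, the whole sequence $Q_n$ converges.
\end{proof}

\section{Groups of charges and well-posedness of the particle system}\label{S4}

In this section and the next, $(Z_i)$ solves \eqref{PS} with $(W_n,K_n)$ in place of $(W,K)$. We write $X_{ij}=X_i-X_j$ and $b_i=\frac1N\sum_jK_n(X_{ij})$.

Let $\tau_1,\dots,\tau_N$ be any stopping times, and let $\cB_t=\{i:\tau_i\le t\}$. Let $m\ge\sqrt N$ and $R\ge2$. Suppose that $\vartheta\le T$ is a stopping time such that for $t<\vartheta$,
\begin{equation}\label{grp}
|\cB_t|\le m,\qquad\jb{Z_i}\le R\quad(i\in\cB_t),\qquad|X_{ij}|\ge1/n\quad(i\ne j\in\cB_t).
\end{equation}
Define the entry cost and the external impulse of the group by
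\[
S_0=\sum_{i:\tau_i<\vartheta}\Big(1+|V_i|^2+\frac1N\sum_{j\in\cB_{\tau_i}\setminus\{i\}}\frac1{|X_{ij}|}\Big)^{1/2}\bigg|_{t=\tau_i},\qquad
J=\frac1N\int_0^\vartheta\sum_{i\in\cB_t,\ j\notin\cB_t}|K_n(X_{ij})|\dd t.
\]

\begin{lemma}\label{vir}
For every $\sigma>0$ there is a random variable $\zeta\ge1$ with $\bE\zeta^2\lesssim1$ for which the following holds. With $\cS=S_0+J+\zeta+R^\sigma m^{\frac12+\frac{3\alpha}{2(1-\alpha)}}$,
\begin{equation}\label{virb}
\sup_{t<\vartheta}\Big(\sum_{i\in\cB_t}|V_i|^2+\frac1N\sum_{i\ne j\in\cB_t}\frac1{|X_{ij}|}\Big)\lesssim\cS^2,\qquad
\int_0^\vartheta\sum_{i\in\cB_t}\frac{|V_i|^2}{\jb{X_i}^3}\dd t\lesssim\sqrt m\,\cS.
\end{equation}
\end{lemma}

\begin{proof}
All sums run over $\cB_t$, and $t<\vartheta$. Let $c_0>0$ be a small constant to be fixed. Use \eqref{cor} with exponent $\sigma/3$, and choose $\lambda$ so that $\lambda^{(1-\alpha)/2}=C_{\sigma/3}R^{\sigma/3}m^{3/2}/c_0$. Then $u_i=u(t,Z_i)$ satisfies
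\begin{equation}\label{ub}
|u_i|,\ |\nabla_vu_i|\le c_0m^{-3/2},\qquad|\lambda u_i|\le G:=C(c_0)R^\sigma m^{\frac{3\alpha}{2(1-\alpha)}}.
\end{equation}
Let $Y_i=V_i+u_i$. Split $b_i=b_i^{\rm in}+b_i^{\rm ex}$ according to whether the source belongs to $\cB_t$. Put
\[
D_t=\frac1N\sum_{i\ne j}|X_{ij}|^{-2},\qquad I=\int_0^\vartheta D_t\dd t.
\]
Then $\sum_i|b_i^{\rm in}|\le D_t$ and $\int_0^\vartheta\sum_i|b_i^{\rm ex}|\le J$. The constants below are independent of $c_0\le\frac14$.

({\sc Step 1}) We begin with the energy
\[
H=1+\frac12\sum_i|Y_i|^2+\frac1{2N}\sum_{i\ne j}|X_{ij}|^{-1},\qquad S=\sup_{t<\vartheta}\sqrt H.
\]
Between entry times, by \eqref{Y}, the drift of $H$ is
\[
\sum_i\big[Y_i\cdot(\lambda u_i+b_i^{\rm ex}+b_i\cdot\nabla_vu_i)+u_i\cdot b_i^{\rm in}+|I+\nabla_vu_i|^2\big],
\]
where $I$ inside the last term is the identity matrix. Apply It\^o's formula to the concave function $\sqrt H$. Its martingale part $M^{(1)}$ has bracket $O(1)$, and its jumps add up to $O(S_0)$. Since $m\lesssim\sqrt m\,G$,
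\begin{equation}\label{en}
S\lesssim S_0+J+\sqrt m\,G+c_0m^{-3/2}I+\sup|M^{(1)}|.
\end{equation}

({\sc Step 2}) Next we bound $I$. Put $e_{ij}=X_{ij}/|X_{ij}|$ and $e_{ii}=0$, and consider $\mathcal M=\sum_{i,j}e_{ij}\cdot Y_i$. We have $|\mathcal M|\lesssim m^{3/2}S$, and the jumps of $\mathcal M$ add up to $O(m^{3/2}S+mS_0)$. The internal forces contribute to its drift
\[
\sum_{i,j}e_{ij}\cdot b_i^{\rm in}=\frac1{2N}\sum_{i\ne k}\sum_j(e_{ij}-e_{kj})\cdot\frac{X_{ik}}{|X_{ik}|^3}\ge D_t.
\]
Indeed, every term is nonnegative because $x\mapsto x/|x|$ is monotone, and the terms $j=i$ and $j=k$ already give $D_t$.

Let $\Pi_{ij}$ be the projection on $e_{ij}^\perp$. The variation of $e_{ij}$ contributes
\[
\frac12\sum_{i\ne j}\frac{\Pi_{ij}(V_i-V_j)\cdot(Y_i-Y_j)}{|X_{ij}|}\ge-\frac18\sum_{i\ne j}\frac{|u_i-u_j|^2}{|X_{ij}|}\ge-\frac{D_t}4-m^2.
\]
Here we used \eqref{ub}, Young's inequality and $Nm^{-6}\le1$. The remaining terms of the drift are bounded in absolute value by $m^2G+2m\sum_i|b_i^{\rm ex}|+D_t/4$. The martingale part $M^{(2)}$ has bracket $O(m^3)$. Hence
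\begin{equation}\label{mor}
m^{-3/2}I\lesssim S+S_0+J+\sqrt m\,G+m^{-3/2}\sup|M^{(2)}|.
\end{equation}
Both $S$ and $I$ are finite by \eqref{grp}. We now fix $c_0$ so small that \eqref{en} and \eqref{mor} combine to give $S+m^{-3/2}I\lesssim\cS$. This holds for any $\zeta\ge1+\sup|M^{(1)}|+m^{-3/2}\sup|M^{(2)}|$, and it proves the first bound in \eqref{virb}.

({\sc Step 3}) Finally, consider $\mathcal V=\sum_i\nabla\jb{X_i}\cdot Y_i$. The function $\jb x$ is convex, so the internal forces contribute a nonnegative term to the drift of $\mathcal V$. Its Hessian has eigenvalues in $[\jb x^{-3},1]$, so
\[
V_i\cdot\nabla^2\jb{X_i}\,Y_i\ge\tfrac12|V_i|^2\jb{X_i}^{-3}-\tfrac12.
\]
We have $|\mathcal V|\lesssim\sqrt m\,S$, the jumps add up to $O(S_0)$, and the martingale part $M^{(3)}$ has bracket $O(m)$. Thus the integral in \eqref{virb} is at most a constant times
\[
\sqrt m\,S+S_0+mG+J+m^{-3/2}I+\sup|M^{(3)}|.
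\]
Adding $m^{-1/2}\sup|M^{(3)}|$ to $\zeta$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(i)]
Fix $N$, and take $\tau_i=0$, $m=N$ and $\sigma=\frac12$. Let $n\ge R^3$, and let $\vartheta$ be the exit time from the set
\[
\Big\{\max_i\jb{Z_i}<R,\ \min_{i\ne j}|X_{ij}|>R^{-3}\Big\},
\]
capped at $T$. Then $J=0$, and $S_0$ is bounded by an a.s.\ finite function of the initial data. By \eqref{virb}, the probability of an exit before time $T$ tends to zero as $R\to\infty$, uniformly in $n\ge R^3$. Until the exit, $K_n$ may be replaced by $K_l$ with $l=\lceil R^3\rceil$. It therefore suffices to prove convergence as $n\to\infty$ for a fixed kernel $K_l$.

Consider first one particle with $b=0$. Its law converges by Proposition \ref{lin}(iii). By \eqref{Vid} and Lemma \ref{mom},
\[
\bE\sup_{t\le T}\Big|\sqrt2B_t-V_t+V_0+\lambda\int_0^tu_{n,\lambda}(s,Z_s)\dd s\Big|\lesssim\lambda^{-(1-\alpha)/2}.
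\]
Since $u_{n,\lambda}$ converges locally uniformly, the pair $(Z,B)$ converges in law.

The system with kernel $K_l$ is obtained from $N$ independent copies of this pair by a Girsanov transform. The densities are bounded in $L^2$. They are approximated in $L^1$, uniformly in $n$, by bounded continuous functionals of $(Z_i,B_i)_i$: replace the stochastic integrals by Riemann sums and truncate. Hence the laws converge.
\end{proof}

\section{Propagation of chaos}\label{S5}

Throughout this section $N$ is large and $n\ge N^7$. We abbreviate $f=f^n$, $\rho=\rho^n$ and $E=E_n$ until Step 3 of the final proof. Fix $\delta\in(0,10^{-4}]$, to be reduced once in terms of $\alpha$, and set
\[
U=N^\delta,\qquad r_0=N^{-1/3},\qquad A=A_0+2,\qquad F_t=|K_n|*\mu_t.
\]

\subsection{Good particles and stopping times}
Introduce the martingales
\[
M_i(t)=\frac1N\sum_j\int_0^tK_n(X_{ji})\cdot\mathrm dB_j,\qquad[M_i]_t=\frac1{N^2}\sum_j\int_0^t|K_n(X_{ji})|^2\dd s.
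\]
Let $\tau_i$ be the first time $t\in[0,T]$ at which one of the following holds, and let $\tau_i=\infty$ if there is none:
\begin{enumerate}[(a)]
\item $\jb{Z_i(t)}\ge U$;
\item $\min_{j\ne i}|X_{ij}(t)|\le N^{-2}$;
\item $|M_i(t)|\ge1$ or $[M_i]_t\ge1$;
\item $\int_0^t(F_s(X_i(s))-A)_+\dd s\ge1$.
\end{enumerate}
Particle $i$ is \emph{good} before $\tau_i$, and $\cB_t=\{i:\tau_i\le t\}$ is the set of \emph{bad} particles. By (d),
\begin{equation}\label{gimp}
\int_0^{\tau_i\wedge T}|b_i|\dd s\le\int_0^{\tau_i\wedge T}F_s(X_i)\dd s\le AT+1.
\end{equation}
Let $\ell_j(t)=U+\int_0^t|V_j|\one_{|X_j|\le2U}\dd s$. Define $\tau$ as the minimum of $T$ and the first time at which
\begin{equation}\label{glob}
\sum_j\ell_j(t)^{1/3}\ge NU\qquad\text{or}\qquad\int_0^t\|(F_s-A)_+\|_{L^1}\dd s\ge UN^{-1/3}.
\end{equation}
Both functionals are continuous in $t$. They do not increase when a particle is omitted from the sums.

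\subsection{Test particle estimates}
For $S\subset\{1,\dots,N\}$ with $|S|=k$, put $\theta_j=\frac1N\sum_{i\in S}K_n(X_{ji})$. Define a measure $\bP^S$ by the density process
\[
\exp\Big(-\frac1{\sqrt2}\sum_{i\in S}M_i(t)-\frac14\int_0^t\sum_j|\theta_j|^2\dd s\Big).
\]
By (c), this density is at least $e^{-k-k^2}$ up to time $\min_{i\in S}\tau_i$. Hence, for a stopping time $\vartheta\le T$ and a variable $\Xi\ge0$ which is measurable at time $\vartheta$,
\begin{equation}\label{cav}
\bE\big[\Xi;\ \vartheta\le\min_{i\in S}\tau_i\big]\le e^{k+k^2}\,\bE^S\big[\Xi;\ \vartheta\le\min_{i\in S}\tau_i\big].
\end{equation}
By Girsanov's theorem, under $\bP^S$ the particles in $S$ exert no force. The other particles then solve a closed system; let $\cG$ be the $\sigma$-field generated by their trajectories. Given $\cG$, the particles in $S$ are independent copies of \eqref{one} in the field $\frac1N\sum_{j\notin S}K_n(\cdot-X_j)$. In particular, Liouville's bound holds for their conditional laws.

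\begin{lemma}\label{few}
Let $\vartheta=\tau_1\wedge\tau$. For every measurable $g\ge0$ on $\R^3$,
\begin{equation}\label{f1}
\bE\int_0^\vartheta\frac1N\sum_{j\ne1}g(X_{1j})\dd t\lesssim U^3\|g\|_1,\qquad
\bE\int_0^\vartheta(F_t(X_1)-A)_+\dd t\lesssim U^4N^{-1/3}.
\end{equation}
Moreover, $\bE|\cB_\tau|\lesssim U^4N^{2/3}$.
\end{lemma}

\begin{proof}
Take $S=\{1\}$. Let $\tau'\ge\tau$ be defined as $\tau$ with particle $1$ omitted. It is $\cG$-measurable. Before $\vartheta$ we have $|V_1|\le U$. So, for every $\cG$-measurable function $h(t,x)\ge0$, Liouville's bound gives
\begin{equation}\label{liou}
\bE^S\Big[\int_0^\vartheta h(t,X_1)\dd t\,\Big|\,\cG\Big]\lesssim U^3\int_0^{\tau'}\|h(t)\|_1\dd t.
\end{equation}
Together with \eqref{cav}, \eqref{glob} and $K_n(0)=0$, this proves \eqref{f1}.

Write $\ell_j=\ell_j(\tau')$, so that $\sum_{j\ne1}\ell_j^{1/3}\le NU$. For a $\cG$-measurable $r\in(0,1]$, let $\mathcal H_j(r)$ be the event that $\jb{Z_1(0)}<U$ and $|X_{1j}(t)|\le r$ for some $t\le\vartheta$. Differentiate $t\mapsto\min(1,(2-|X_{1j}|/r)_+)$. We find that on $\mathcal H_j(r)$,
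\[
1\le\one_{|X_{1j}(0)|\le2r,\ |V_1(0)|\le U}+\frac1r\int_0^\vartheta\one_{|X_{1j}|\le2r}\big(U+|V_j|\one_{|X_j|\le2U}\big)\dd t.
\]
By \eqref{liou},
\begin{equation}\label{hit}
\bP^S(\mathcal H_j(r)\mid\cG)\lesssim U^3r^2\ell_j.
\end{equation}
Choose $r_j=(N^2\ell_j)^{-1/3}$. Since $[M_1]_\vartheta\le1$, we have
\[
[M_1]_\vartheta\le\sum_{j\ne1}\Big(\one_{\mathcal H_j(r_j)}+\frac1{N^2}\int_0^\vartheta|X_{1j}|^{-4}\one_{|X_{1j}|>r_j}\dd t\Big).
\]
By \eqref{liou} and \eqref{hit}, the conditional expectation of the right side is at most
\[
CU^3\sum_{j\ne1}\big(r_j^2\ell_j+N^{-2}r_j^{-1}\big)\lesssim U^3N^{-4/3}\sum_{j\ne1}\ell_j^{1/3}\le U^4N^{-1/3}.
\]
So $\bE[M_1]_\vartheta\lesssim U^4N^{-1/3}$ by \eqref{cav}.

If $\tau_1\le\tau$, then one of (a)--(d) holds at time $\vartheta$.
\begin{itemize}
\item Case (a) has probability $O(U^{-p})$ for every $p$, by \eqref{gimp} and Lemma \ref{mom}.
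\item Outside case (a), case (b) has probability $O(U^6/N)$, by \eqref{cav}, \eqref{hit} and $\sum_{j\ne1}\ell_j\le(NU)^3$.
\item Case (c) has probability at most $2\bE[M_1]_\vartheta$, by Chebyshev's inequality.
\item Case (d) has probability $O(U^4N^{-1/3})$, by \eqref{f1}.
\end{itemize}
Exchangeability gives the last claim.
\end{proof}

Define the empirical measure of the good particles and its weighted, smoothed density:
\[
\nu_t=\frac1N\sum_i\one_{t<\tau_i}\delta_{Z_i(t)},\qquad\varpi_t(x)=\frac1N\sum_i\one_{t<\tau_i}\jb{Z_i(t)}^2\eta_{r_0}(x-X_i(t)).
\]

\begin{lemma}\label{den}
For every integer $p\ge1$, we have $\sup_{t\le T}\bE\|\varpi_t\|_p^p\le C_p$.
\end{lemma}

\begin{proof}
Expand the $p$-th power. Consider a term with a set $S$ of $k$ distinct indices, of multiplicities $(a_i)_{i\in S}$, and apply \eqref{cav} to it. By \eqref{gimp}, the event $\{t<\tau_i\}$ is contained in
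\[
\mathcal A_i=\Big\{\int_0^t\frac1N\sum_{j\notin S}|K_n(X_{ij})|\dd s\le AT+1\Big\}.
\]
This event depends only on $\cG$ and on particle $i$. Let $g_i$ be the density of the measure $\bE^S[\one_{\mathcal A_i}\jb{Z_i(t)}^{2a_i};X_i(t)\in\mathrm dx\mid\cG]$. We apply Lemma \ref{mom} conditionally on $\cG$, together with Liouville's bound and \eqref{i1}. This gives $\|g_i\|_k\le C_p$.

By conditional independence and H\"older's inequality, the expectation of the term is at most
\[
C_pN^{-p}\,\bE^S\int\prod_{i\in S}\eta_{r_0}^{a_i}*g_i\dd x\lesssim N^{-p}r_0^{-3(p-k)}=N^{-k}.
\]
There are $O(N^k)$ such terms.
\end{proof}

\subsection{Stability}
Put
\[
D(t)=\|\nu_t-f_t\|_*,\qquad\cI(t)=\frac1N\sum_i\int_0^{t\wedge\tau_i}\jb{Z_i}\,|b_i-E(s,X_i)|\dd s.
\]

\begin{lemma}\label{stab}
There is a random variable $\xi$ with $\bE\xi\lesssim N^{-1/180}$ such that
\[
\sup_{t\le\tau}D(t)+\cI(\tau)\le\xi\exp\Big(C\int_0^T\|\varpi_t\|_9\dd t\Big).
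\]
\end{lemma}

\begin{proof}
Let $r=h=N^{-1/20}$. Call a nonnegative random variable \emph{small} if its expectation is $O(N^{-1/180})$. We show that for all $t\le\tau$,
\begin{equation}\label{two}
D(t)\le\xi_1+C\cI(t),\qquad\cI(t)\le\xi_2+C\int_0^t\|\varpi_s\|_9D(s)\dd s,
\end{equation}
with $\xi_1$ and $\xi_2$ small. The lemma then follows from Gronwall's inequality.

({\sc Step 1}) Fix $t$ and a smooth $\psi$, and let $\varphi$ solve \eqref{back}. Then $\jb{f_t,\psi}=\jb{f_0,\varphi(0)}$. Apply It\^o's formula to $\varphi(s,Z_i(s))$ up to time $t\wedge\tau_i$, and average over $i$. By Proposition \ref{lin}(ii),
\begin{equation}\label{dual}
|\jb{\nu_t-f_t,\psi}|\le|R_t(\psi)|+\|\psi\|_\infty|\cB_t|/N+C\|\psi\|_\cC\,\cI(t),
\end{equation}
where
\[
R_t(\psi)=\jb{\mu_0-f_0,\varphi(0)}+\frac{\sqrt2}N\sum_i\int_0^{t\wedge\tau_i}\nabla_v\varphi(s,Z_i)\cdot\mathrm dB_i.
\]
We have $\bE|R_t(\psi)|\lesssim UN^{-1/2}\|\psi\|_\cC$. The same It\^o formula expresses $R_t$ by ordinary integrals, so $R_t$ is linear in $\psi$ path by path.

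Now let $\|\psi\|_\cC\le1$. Cut $\psi$ off smoothly between $|z|=2U$ and $|z|=4U$. Convolve the result with $\eta_r\otimes\eta_r$, and call it $\psi'$. Then $\|\psi'\|_\cC\lesssim1$. By (a) and the moments of $f$, we have $|\jb{\nu_t-f_t,\psi-\psi'}|\lesssim r^{2/3}$. Moreover,
\[
|R_t(\psi')|\le R^*_t:=\int_{|y|\le4U}\big|R_t\big((\eta_r\otimes\eta_r)(\cdot-y)\big)\big|\dd y,\qquad\bE R_t^*\lesssim U^7r^{-8}N^{-1/2}.
\]
The sum of $R^*_t$ over the grid $h\mathbb Z\cap[0,T]$ has expectation $O(U^7N^{-1/20})$, so it is small. By Lemma \ref{few}, $|\cB_\tau|/N$ is small. Thus \eqref{dual} gives the first inequality of \eqref{two} at grid points $t\le\tau$.

To fill in the grid, let $\omega_i$ be the modulus of continuity of $Z_i$ on $[0,\tau_i\wedge\tau]$ at lag $h$. Since $|b_i|\le A+(F(X_i)-A)_+$, Lemma \ref{mom} and \eqref{f1} give
\[
\bE\omega_i\lesssim Uh+h^{1/6}+U^4N^{-1/3}\lesssim N^{-1/120}.
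\]
For $s,t\le\tau$ with $|t-s|\le h$, we have
\[
\|\nu_t-\nu_s\|_*\lesssim\frac1N\sum_i\omega_i^{2/3}+\frac{|\cB_\tau|}N.
\]
The right side is small by Jensen's inequality. Likewise $\|f_t-f_s\|_*\lesssim h^{1/9}=N^{-1/180}$. This proves the first inequality of \eqref{two}.

({\sc Step 2}) Put $K^>=K*\eta_r$ and $K^<=K_n-K^>$. We have $|K^>|\lesssim r^{-2}$ and $|\nabla K^>|\lesssim r^{-3}$. By Newton's theorem, $|K^<|\le2|x|^{-2}\one_{|x|\le r}$. Also $K^<(0)=0$. Decompose
\[
b_i-E(X_i)=\big[K^<*\mu-K^<*\rho+K^>*(\mu-\nu)+K^>*(\nu-f)\big](X_i).
\]
The first term contributes to $\cI(\tau)$ a variable of expectation $O(U^4r)$, by \eqref{f1}. The second contributes $O(Ur^{1/4})$, because $\|\rho\|_4\lesssim1$. The third contributes $O(Ur^{-2}|\cB_\tau|/N)$. All three are small.

For the last term, set $e_s=K^>*(\nu_s-f_s)$. We smooth $\nu_s$ at scale $r_0$ and use \eqref{i3}:
\[
\big\langle\nu_s,\jb z|e_s|\big\rangle\lesssim Ur_0r^{-3}+\int\jb x^{-1}|e_s|\,\varpi_s\dd x\lesssim Ur_0r^{-3}+\|\varpi_s\|_9D(s).
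\]
Since $Ur_0r^{-3}$ is small, the second inequality of \eqref{two} follows.
\end{proof}

\subsection{Proof of Theorem \ref{T2}(ii) and (iii)}
Set
\[
m=U^5N^{2/3},\qquad r_1=N^{-1/2000},\qquad p=4000,\qquad\mathcal T=\{t\le T:\|\varpi_t\|_p>r_1^{-1/4}\}.
\]
By Lemma \ref{den}, $\bE|\mathcal T|\lesssim r_1^{p/4}=N^{-1/2}$.

We shall apply Lemma \ref{vir} to the bad particles, with this $m$, with $R=N^3$ and with $\sigma=\delta/3$. We take for $\vartheta$ the minimum of $\tau$ and the first time at which $|\cB_t|>m$, or a bad particle has $\jb{Z_i}\ge N^3$, or two bad particles are within distance $N^{-7}$. Let $\zeta$ be the variable given by that lemma.

Let $\Omega_N$ be the event on which all $\tau_i$ are positive and
\[
|\cB_\tau|\le m,\qquad\xi\le N^{-1/190},\qquad\int_0^T\|\varpi_t\|_9\dd t\le\sqrt{\log N},\qquad|\mathcal T|\le N^{-1/3},\qquad\zeta\le N.
\]
Since $f_0$ is bounded and has all moments, the probability that some $\tau_i$ vanishes is $O(1/N)$. By Lemmas \ref{few}, \ref{den} and \ref{stab} and Markov's inequality, $\bP(\Omega_N^c)\lesssim(\log N)^{-4}$. On $\Omega_N$, Lemma \ref{stab} gives
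\begin{equation}\label{close}
\sup_{t\le\tau}\|\mu_t-f_t\|_*+\cI(\tau)\le\tfrac12N^{-1/200}.
\end{equation}
We now show that on $\Omega_N$ neither inequality in \eqref{glob} holds at time $\tau$, so that $\tau=T$.

({\sc Step 1}) We treat the lengths. When a particle becomes bad, it has $\jb{Z_i}\le U$ and lies at distance at least $N^{-2}$ from all the others. Hence $S_0\lesssim m(U+\sqrt{mN})\lesssim U^8N^{3/2}$. By \eqref{gimp}, $J\le N(AT+1)$.

Since $\alpha<\frac23$, we have $\frac\alpha{1-\alpha}<2$. So there is $c=c(\alpha)>0$ such that, for $\delta$ small and with an absolute constant $C'$,
\[
\cS\lesssim U^{C'}\big(N^{3/2}+N^{\frac13+\frac\alpha{1-\alpha}}\big)\lesssim N^{7/3-c}.
\]
By \eqref{virb}, before $\vartheta$ the bad particles have $\jb{Z_i}\lesssim N^{7/3}$ and mutual distances $\gtrsim N^{-17/3}$. By continuity, $\vartheta=\tau$.

Let $\ell_j^{\rm b}$ be the part of $\ell_j(\tau)$ accumulated after $\tau_j$, so that $\ell_j(\tau)\le(T+1)U+\ell_j^{\rm b}$. By the Cauchy--Schwarz inequality and the second bound in \eqref{virb},
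\[
\sum_j\ell_j^{\rm b}\lesssim\big(mU^3\sqrt m\,\cS\big)^{1/2}\lesssim U^6N^{5/3-c/2}.
\]
Therefore, for $\delta<c/36$,
\[
\sum_j\ell_j(\tau)^{1/3}\lesssim NU^{1/3}+m^{2/3}\Big(\sum_j\ell_j^{\rm b}\Big)^{1/3}\lesssim NU^{1/3}+U^6N^{1-c/6}=o(NU).
\]

({\sc Step 2}) We treat the field. We have $|K_n|\le k_1+k_2+k_3$, where
\[
k_1=\max(|x|,r_1)^{-2},\qquad k_2=|x|^{-2}\one_{r_0<|x|\le r_1},\qquad k_3=|x|^{-2}\one_{|x|\le r_0}.
\]
Let $t\le\tau$. Since $\|k_1\|_\cC\lesssim r_1^{-3}$, Proposition \ref{apr} and \eqref{close} give $k_1*\mu_t\le A_0+1$. Next, $k_2\lesssim(|x|^{-2}\one_{|x|\le2r_1})*\eta_{r_0}$. So for $t\notin\mathcal T$,
\[
k_2*\nu_t\le Cr_1^{1/2}\|\varpi_t\|_p\le1.
\]
It follows that
\[
(F_t-A)_+\le k_3*\mu_t+k_2*(\mu_t-\nu_t)+\one_{t\in\mathcal T}\,k_2*\nu_t.
\]
Since $r_1U^5\le1$, we obtain
\[
\int_0^\tau\|(F_t-A)_+\|_{L^1}\dd t\lesssim r_0+r_1m/N+|\mathcal T|\lesssim N^{-1/3}=o(UN^{-1/3}).
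\]
Hence $\tau=T$ on $\Omega_N$.

({\sc Step 3}) We have proved that for large $N$ and all $n\ge N^7$,
\[
P^N_n\Big(\sup_{t\le T}\|\mu_t-f^n_t\|_*>\tfrac12N^{-1/200}\Big)\lesssim(\log N)^{-4}.
\]
From now on $f$ denotes the marginals of $Q$ again. As $n\to\infty$, we have $\sup_t\|f_t^n-f_t\|_*\to0$ and $P^N_n\to P^N$. The event in (ii) is open in path space, so (ii) follows from the portmanteau theorem. Small values of $N$ are covered by enlarging $C$.

({\sc Step 4}) For (iii), choose $n=n(N)\ge N^7$ so large that $P^N_n$ and $P^N$ are within Prokhorov distance $1/N$. By exchangeability, Lemma \ref{few}, \eqref{close} and Steps 1--2, for each fixed $i$,
\begin{equation}\label{last}
\bP(\tau_i\le T)\to0,\qquad\int_0^T\jb{Z_i}\,|b_i-E_n(t,X_i)|\dd t\to0\quad\text{in probability}.
\end{equation}
Together with Lemma \ref{mom}, this shows that the laws of $(Z_1,\dots,Z_k)$ are tight.

Let $s<t$ and $\psi_1,\dots,\psi_k\in C_c^\infty(\R^6)$, and let $\varphi^n_i$ solve \eqref{back} with field $E_n$ and terminal value $\psi_i$. Apply It\^o's formula to $\prod_i\varphi_i^n(\cdot,Z_i)$, stopped when one of the integrals in \eqref{last} reaches a given small level. By Proposition \ref{lin}(ii) and \eqref{last}, every bounded continuous functional $\Xi$ of the $k$ paths up to time $s$ satisfies
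\[
\bE\Big[\Xi\prod_{i\le k}\psi_i(Z_i(t))\Big]-\bE\Big[\Xi\prod_{i\le k}\varphi_i^n(s,Z_i(s))\Big]\to0.
\]
By Proposition \ref{lin}(iii), $\varphi_i^n$ converges locally uniformly to a bounded continuous function $\varphi_i$. So under every limit law, the two expectations are equal when $\varphi^n_i$ is replaced by $\varphi_i$. The same identity holds under $Q^{\otimes k}=\lim Q_n^{\otimes k}$. These identities and the initial law $f_0^{\otimes k}$ determine the finite-dimensional distributions. Hence every limit law equals $Q^{\otimes k}$. \qed

\begin{thebibliography}{99}

\bibitem{BIR} L. Bondi, E. Issoglio and F. Russo, Interacting particles in random irregular media. arXiv:2610.39903.

\bibitem{Bo} F. Bouchut, Existence and uniqueness of a global smooth solution for the Vlasov--Poisson--Fokker--Planck system in three dimensions. \emph{J. Funct. Anal.} 111 (1993).

\bibitem{BDJ} D. Bresch, M. Duerinckx and P.-E. Jabin, A duality method for mean-field limits with singular interactions. arXiv:2402.04695.

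\bibitem{BJS} D. Bresch, P.-E. Jabin and J. Soler, A new approach to the mean-field limit of Vlasov--Fokker--Planck equations. arXiv:2203.15747.

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$. \emph{Comm. Pure Appl. Math.} 57 (2004).

\bibitem{DJ} M. Duerinckx and P.-E. Jabin, A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations. arXiv:2608.04104.

\bibitem{FP} M. Feistl-Held and P. Pickl, On the mean-field limit for the Vlasov--Poisson system. Preprint (2025).

\bibitem{FW} X. Feng and Z. Wang, Modulated Gibbs measure and mean-field limit for 3D Vlasov--Poisson--Fokker--Planck equations. arXiv:2609.08640.

\bibitem{HZZ} Z. Hao, X. Zhang and X. Zhao, Quantitative propagation of chaos and fluctuations for kinetic McKean--Vlasov SDEs with singular interaction kernels. arXiv:2607.13379.

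\bibitem{HZZZ} Z. Hao, X. Zhang, R. Zhu and X. Zhu, Singular kinetic equations and applications. \emph{Ann. Probab.} 52 (2024); arXiv version of August 2021.

\bibitem{JW} P.-E. Jabin and Z. Wang, Mean field limit and propagation of chaos for Vlasov systems with bounded forces. \emph{J. Funct. Anal.} 271 (2016).

\bibitem{JTT} J.-F. Jabir, D. Talay and M. Toma\v sevi\'c, Mean-field limit of a particle approximation of the one-dimensional parabolic-parabolic Keller--Segel model without smoothing. \emph{Electron. Commun. Probab.} 23 (2018).

\bibitem{JWu} N. Jiang and J. Wu, Quantitative propagation of chaos in total variation for unregularized Vlasov--Riesz--Fokker--Planck systems. arXiv:2609.23709.

\bibitem{LP} P.-L. Lions and B. Perthame, Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system. \emph{Invent. Math.} 105 (1991).

\bibitem{NN} P. T. Nam and T. T. Nguyen, Propagation of chaos with singular potentials: a weighted duality approach. arXiv:2611.25687.

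\bibitem{Pa} C. Pallard, Moment propagation for weak solutions to the Vlasov--Poisson system. \emph{Comm. Partial Differential Equations} 37 (2012).

\bibitem{Pf} K. Pfaffelmoser, Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data. \emph{J. Differential Equations} 95 (1992).

\bibitem{Sc} J. Schaeffer, Global existence of smooth solutions to the Vlasov--Poisson system in three dimensions. \emph{Comm. Partial Differential Equations} 16 (1991).

\bibitem{Zv} A. K. Zvonkin, A transformation of the phase space of a diffusion process that removes the drift. \emph{Mat. Sb.} 93 (1974).

\end{thebibliography}

\end{document}
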